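\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

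\begin{document}

\title[Fulton-Hansen theorem for homogeneous spaces]{An optimal Fulton-Hansen theorem for \\ arbitrary homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Fulton-Hansen theorem, for higher homotopy groups, on every homogeneous space of a complex linear algebraic group $G$. The range is given by half the dimension of the smallest nonzero coadjoint orbit, and this is optimal for every simple $G$. For the rational cohomology of flag varieties, the optimal range is given by the Coxeter number.
\end{abstract}

\maketitle

Let $Y_1,Y_2$ be smooth varieties with quasi-finite maps to $\PP^l$, of codimensions $c_1,c_2$. The theorem of Fulton and Hansen \cite{FH}, as extended in \cite{Del, FL, GM}, determines the homotopy groups of the intersection of general translates of the $Y_i$ in degrees $<l-c_1-c_2$. What takes the place of the number $l$ on other homogeneous spaces?

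For compact subvarieties of a flag variety, an answer is given by the coampleness of the tangent bundle \cite{Som, Fal, Gol, SV}; see \cite{SW, Sen} for proofs that use geodesics. On noncompact spaces there are the results of \cite{Som, Kol}, where one of the subvarieties is compact. Koll\'ar and Landesman \cite{KL} dispense with both positivity and compactness. They need instead a fixed point that lies on a nondegenerate component of $Y_1\cap Y_2$, and their method is limited to $\pi_0$ and $\pi_1$. They also point out that it does not recover all the bounds of \cite{Fal, Gol}.

Our aim is to show that there is a theorem in all degrees that needs no positivity, no compactness, no fixed point and no nondegeneracy. It applies, for instance, to two subvarieties of $\SL_{l+1}$, an affine variety with trivial tangent bundle, and gives the same range there as on $\PP^l$. The source of connectedness is the noncommutativity of the group.

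\begin{notation}\label{main.not}
We work over $\CC$, except in Lemma~\ref{count.lem} and Corollary~\ref{almost.cor}. Varieties are pure dimensional, but may be reducible. Let $G$ be a connected linear algebraic group of dimension $n>0$, with Lie algebra $\g$. Set
$$
\rho(G):=\tfrac12\min\bigl\{\dim G\cdot\xi\ :\ 0\neq \xi\in\g^*\bigr\}.
$$
If $G$ is simple, that is, if $\g$ is simple, then $h$ and $h^\vee$ denote the Coxeter number and the dual Coxeter number. In this case $\rho(G)=h^\vee-1$ by \cite{Wan}.
$$
\begin{array}{c|ccccccccc}
 & A_l & B_l & C_l & D_l & E_6 & E_7 & E_8 & F_4 & G_2\\ \hline
h^\vee-1 & l & 2l-2 & l & 2l-3 & 11 & 17 & 29 & 8 & 3\\
h-1 & l & 2l-1 & 2l-1 & 2l-3 & 11 & 17 & 29 & 11 & 5
\end{array}
$$
Let $H\subset G$ be any closed subgroup, $X=G/H$, and $p_i:Y_i\to X$ quasi-finite morphisms. Set $c_i:=\dim X-\dim Y_i$. For $g\in G$ consider the fiber product and the homotopy fiber product
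$$
\begin{array}{l}
F_g:=Y_1\times_X gY_2=\{(y_1,y_2): p_1(y_1)=gp_2(y_2)\},\\[2pt]
\Phi_g:=\{(y_1,y_2,\gamma): \gamma \mbox{ is a path in $X$ from $gp_2(y_2)$ to $p_1(y_1)$}\}.
\end{array}
$$
Constant paths give an inclusion $F_g\subset\Phi_g$. The projection $\Phi_g\to Y_1\times Y_2$ is a fibration whose fiber is the loop space $\Omega X$, and the homotopy type of $\Phi_g$ depends only on the homotopy classes of the $p_i$.

A map is {\it $r$-connected} if it is bijective on $\pi_j$ for $j<r$ and surjective on $\pi_r$, for all base points. There is no condition if $r<0$.
\end{notation}

\begin{thm}\label{main.thm}
Let $X$ be a homogeneous space of a connected linear algebraic group $G$. Let $Y_1,Y_2$ be smooth varieties and $p_i:Y_i\to X$ quasi-finite morphisms. Then
$$
F_g\to\Phi_g \qtq{is} \bigl(\rho(G)-c_1-c_2\bigr)\mbox{-connected}
$$
for general $g\in G$. If the $Y_i$ are proper, then this holds for every $g\in G$.
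\end{thm}

For $(G,X)=(\SL_{l+1},\PP^l)$ this is the classical theorem. For full flag varieties, and for all flag varieties of simply laced simple groups, $\rho(G)$ equals the coampleness computed in \cite{Gol}. (For some partial flag varieties of the other types the coampleness is larger.) With rational coefficients we can go beyond the bounds of \cite{Som, Gol}.

\begin{thm}\label{cox.thm}
Let $G$ be simple and $X=G/P$, where $P\subsetneq G$ is parabolic.
\begin{enumerate}
\item Let $Y_1,Y_2$ be local complete intersections and $p_i:Y_i\to X$ quasi-finite morphisms. Then
$$
H^j(\Phi_g,F_g;\QQ)=0\qtq{for} j\leq h-1-c_1-c_2
$$
for general $g$, and for every $g$ if the $Y_i$ are proper.
\item Let $Y\subset X$ be a nonempty, closed, local complete intersection of codimension $c$. Then $H^j(X,Y;\QQ)=0$ for $j\leq h-2c$.
\end{enumerate}
\end{thm}

For the Lagrangian Grassmannian $\LG(l,2l)$, coampleness gives (2) for $j\leq l+1-2c$. Our range is $j\leq 2l-2c$, and it is sharp by Example~\ref{lg.exmp}. In fact, neither $\rho(G)$ nor $h-1$ can be increased for any simple group.

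\begin{thm}\label{sharp.thm}
Let $G$ be simple, $B\subset G$ a Borel subgroup and $g\in G$ general.
\begin{enumerate}
\item There are Schubert cells $Y_1,Y_2\subset G/B$ such that $F_g\to\Phi_g$ is not $\bigl(\rho(G)-c_1-c_2+1\bigr)$-connected.
\item For every parabolic $P\subsetneq G$ there are Schubert cells $Y_1,Y_2\subset G/P$ such that $H^{h-c_1-c_2}(\Phi_g,F_g;\QQ)\neq 0$.
\end{enumerate}
\end{thm}

We first prove Theorem~\ref{main.thm}, by Morse theory. It is enough to treat $X=G$, where $F_g$ is a fiber of a multiplication map. The quadratic term of the multiplication is the Lie bracket, so the Kirillov-Kostant form $\xi([a,b])$ appears in every Hessian that we meet. This form is alternating, while the contributions of the $Y_i$ and of their boundaries are symmetric, and therefore they cannot cancel it.

Next we derive a version for almost homogeneous spaces; this is the only statement that we prove in all characteristics. Theorem~\ref{cox.thm} is then proved with $D$-modules. We end with examples and the proof of Theorem~\ref{sharp.thm}.

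\subsection*{Proof of the main theorem}{\ }

The {\it index} of a real quadratic form is the largest real dimension of a subspace on which it is negative definite. The following estimate is the key point. Note that $\delta$ does not depend on the $Q_i$.

\begin{lem}\label{index.lem}
Let $V$ be a Hermitian vector space of dimension $n$. Let $\mathcal K$ be a compact set of pairs $(\omega,S)$, where
\begin{enumerate}
\item $\omega$ is an alternating, complex bilinear form on $V$ of rank $\geq 2\rho$, and
\item $S$ is a real quadratic form on $V$ such that $S(v)+S(\sqrt{-1}v)<0$ for some $v$.
\end{enumerate}
Then there is a $\delta>0$ with the following property. For every $(\omega,S)\in\mathcal K$, all complex subspaces $T_i\subset V$ of codimension $c_i$, and all complex quadratic forms $Q_i$ on $T_i$, the form
$$
\mathcal H_\delta(a,b):=\re\bigl(\omega(a,b)+Q_1(a)+Q_2(b)\bigr)+S(a+b)+\delta\bigl(|a|^2+|b|^2\bigr)
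$$
on $T_1\oplus T_2$ has index $>r:=\rho-c_1-c_2$.
\end{lem}

Proof. We first show that $\mathcal H_0$ has index $>r$. Set $T:=T_1\oplus T_2$ and $\tau(a,b):=a+b$. Let $\langle\ ,\ \rangle$ be the symmetric bilinear form of the complex quadratic form $\omega(a,b)+Q_1(a)+Q_2(b)$. Set
$$
R_0:=\{x\in\ker\tau: \langle x,T\rangle=0\}.
$$
If $(a,-a)$ and $(a',-a')$ are in $R_0$, then
$$
0=\bigl\langle (a,-a),(a',0)\bigr\rangle=\tfrac12\omega(a,a')+Q_1(a,a').
$$
Interchanging $a$ and $a'$ shows that $\omega(a,a')=0$. Thus $R_0$ is isomorphic to an $\omega$-isotropic subspace of $V$, and $\dim R_0\leq n-\rho$.

The forms $\langle\ ,\ \rangle$ and $\mathcal H_0$, and the map $\tau$, descend to $\bar T:=T/R_0$. The kernel $K\subset\bar T$ of $\tau$ satisfies
$$
\dim K\geq (2n-c_1-c_2-\rank\tau)-(n-\rho)=r+(n-\rank\tau).
\eqno{(\ref{index.lem}.3)}
$$
Write $K=K'\oplus R$, where $R$ is the radical of $\langle\ ,\ \rangle|_K$, and let $E\subset\bar T$ be the orthogonal complement of $K'$ for $\langle\ ,\ \rangle$. Since $\tau(K')=0$, the decomposition $\bar T=K'\oplus E$ is also orthogonal for $\mathcal H_0$.

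On $K'$, the form $\mathcal H_0$ is the real part of a nondegenerate complex form, so its index is $\dim K'$. The subspace $R\subset E$ is isotropic for $\mathcal H_0$. As we have divided by $R_0$, it meets the radical of $\mathcal H_0|_E$ only in $0$. Hence $\mathcal H_0|_E$ has index $\geq\dim_{\RR}R=2\dim R$, and $\mathcal H_0$ has index $\geq\dim K+\dim R$. By (\ref{index.lem}.3) we are done, unless $R=0$ and $\tau$ is surjective. In that case $\tau:E\to V$ is an isomorphism. Choose $x\in E$ with $\tau(x)=v$ as in (2). Then $\mathcal H_0(x)+\mathcal H_0(\sqrt{-1}x)<0$, so $E$ supplies one more negative direction.

Assume now that no $\delta>0$ works. We get a sequence of counterexamples with $\delta\to 0$, and we may assume that the $c_i$ are constant. Each $T_i$ has an orthonormal basis in which $Q_i=\sum\lambda_jz_j^2$ with $\lambda_j\geq 0$ (Takagi factorization). After passing to a subsequence, these bases and the pairs $(\omega,S)$ converge, and each $\lambda_j$ converges in $[0,\infty]$. Using the bases, we view all the $\mathcal H_\delta$ as forms on one space $\CC^e\oplus\CC^d$, where $\CC^d$ collects the coordinates for which $\lambda_j\to\infty$.

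The restrictions to $\CC^e$ converge to a form of the type $\mathcal H_0$, for two subspaces whose codimensions add up to $c_1+c_2+d$. By the first part, this limit is negative definite on a real subspace $L$ of dimension $>r-d$. On $L\oplus\sqrt{-1}\,\RR^d$, the form $\mathcal H_\delta$ is the sum of a convergent form and of $-\sum\lambda_j|z_j|^2$, where $j$ runs through the last $d$ coordinates. It is therefore eventually negative definite, a contradiction. \qed
\medskip

Fix a closed embedding of $G$ into a special linear group, and let $\|\ \|$ denote the Hilbert-Schmidt norm on matrices. Thus $\|x\|\geq 1$ on $G$.

\begin{lem}\label{exh.lem}
Let $W$ be a smooth variety and $f:W\to G$ a quasi-finite morphism. Then there are a proper, smooth, semialgebraic function $\theta:W\to[1,\infty)$ and a constant $C$ such that the Levi form $L$ of $\log\theta$ satisfies
$$
L(z)<C\min\bigl\{\|df(z)\cdot f(w)^{-1}\|^2,\ \|f(w)^{-1}\cdot df(z)\|^2\bigr\}
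$$
for every $w\in W$ and every nonzero $z\in T_wW$.
\end{lem}

Proof. By Zariski's main theorem, $W$ is open in an affine variety $\bar W$ that is finite over $G$. Choose regular functions $h_j$ on $\bar W$ whose common zero set is $\bar W\setminus W$, and which define an immersion of $W$ into a projective space. They are integral over $\CC[G]$, so after scaling we have $\sum|h_j|^2\leq\|f\|^{2D}$ for some integer $D\geq 0$. Set
$$
\theta:=\|f\|^{2D+2}\big/\textstyle{\sum}|h_j|^2\ \geq\ \|f\|^2.
$$
Where $\theta$ is bounded, $\|f\|$ is bounded above and $\sum|h_j|^2$ is bounded away from $0$. So $\theta$ is proper. The Levi form of $\log\sum|h_j|^2$ is positive definite, and that of $\log\|f\|^2$ is at most $\|df\|^2/\|f\|^2$. It remains to note that the norm is submultiplicative. \qed

\begin{notation}\label{lift.not}
In the setting of Notation~\ref{main.not}, let
$$
I:=\{(g,y_1,y_2): p_1(y_1)=gp_2(y_2)\}\qtq{with projection}\pi:I\to G.
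$$
Then $\pi^{-1}(g)=F_g$. The homotopy fiber of $\pi$ over $g$ consists of the points $(g',y_1,y_2)\in I$ together with a path $\gamma$ from $g$ to $g'$. It maps to $\Phi_g$ by $\gamma\mapsto\gamma\cdot p_2(y_2)$. This is a map of fibrations over $Y_1\times Y_2$, and it is a weak equivalence on the fibers since $G\to X$ is a fiber bundle. We may thus identify $\Phi_g$ with the homotopy fiber of $\pi$.

Set $W_i:=Y_i\times_XG$; it has dimension $n-c_i$. Let $f_1:W_1\to G$ be the projection, and $f_2:W_2\to G$ the projection followed by the inverse. Both are quasi-finite. The product map
$$
f:W:=W_1\times W_2\to G,\qquad f(w_1,w_2):=f_1(w_1)f_2(w_2),
\eqno{(\ref{lift.not}.1)}
$$
is the composite of $\pi$ with a principal $H$-bundle $W\to I$.

We also need finite dimensional models of the space of paths starting at a given $g\in G$. Fix an open neighborhood $\Omega\subset G$ of $1$ and a semialgebraic diffeomorphism $(\Omega,1)\cong(\RR^{2n},0)$. For $N\geq 1$ set
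$$
M:=\Omega^N\qtq{and} u:M\to G,\quad u(m_1,\dots,m_N):=m_N\cdots m_1g.
$$
Let $\psi$ be the square of the Euclidean norm on $M\cong\RR^{2nN}$. Set $W_M:=W\times_GM$ and $I_M:=I\times_GM$. We view $\psi$ as a function on these spaces too. Since $u$ is a submersion, $W_M$ is a manifold if the $Y_i$ are smooth.
\end{notation}

\begin{prop}\label{morse.prop}
Assume that the $Y_i$ are smooth. Let $j\leq r:=\rho(G)-c_1-c_2$ and $s>0$. Then every map of a $j$-disc to $W_M$ that sends the boundary to $(\psi=0)$ is homotopic, relative to the boundary, to a map into $(\psi<s)$.
\end{prop}

Proof. Choose $t>s$ such that the disc maps into $(\psi<t)$. Let $\theta_i$ be given by Lemma~\ref{exh.lem} for $f_i$, and set $\theta:=\theta_1\theta_2$. We use the function
$$
\Psi:=\chi(\psi)+\eta\log\theta\qtq{on $W_M$, where}\chi(x):=-(1+x)^{-k}.
$$
First we choose a large integer $k$, and then a small $\eta>0$. Note that $\chi$ is increasing and that $\bigl(\Psi\leq\chi(t)\bigr)$ is compact.
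\medskip

{\it Step \ref{morse.prop}.1. The choice of $k$.} Consider the compact set
$$
Z:=\{m\in M:\ s/4\leq\psi(m)\leq t\ \mbox{ and }\ d\psi|_{\ker du_m}=0\}.
$$
For $m\in Z$ and small $v\in\g$ set $\phi_m(v):=\psi(m_1,\dots,m_{N-1},e^vm_N)$. Write $d\phi_m(0)=\re\xi_m$ with $\xi_m\in\g^*$. The directions $v$ are complementary to $\ker du_m$ and $d\psi_m\neq 0$, so $\xi_m\neq 0$. We have
$$
\chi\bigl(\phi_m(v)\bigr)=\chi\bigl(\psi(m)\bigr)+\chi'\bigl(\psi(m)\bigr)\bigl(\re\xi_m(v)+S_m(v)\bigr)+O\bigl(\|v\|^3\bigr),
$$
where
$$
S_m(v)=\tfrac12\, d^2\phi_m(0)(v,v)-\frac{k+1}{2\bigl(1+\psi(m)\bigr)}\bigl(\re\xi_m(v)\bigr)^2.
$$
Since $Z$ is compact, we can fix $k$ so large that every $S_m$ satisfies (\ref{index.lem}.2). The rank of the form
$$
\omega_m(a,b):=\tfrac12\,\xi_m\bigl([a,b]\bigr)
$$
is $\dim G\cdot\xi_m\geq 2\rho(G)$. Let $\delta$ be given by Lemma~\ref{index.lem} for $V=\g$ and $\mathcal K=\{(\omega_m,S_m):m\in Z\}$.
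\medskip

{\it Step \ref{morse.prop}.2. The position of the critical points.} Let $\Sigma_\eta$ be the set of critical points of $\Psi$. It is defined by $d\chi(\psi)+\eta\,d\theta/\theta=0$, so the $\Sigma_\eta$ form a semialgebraic family. In particular, $\Sigma_\eta$ has finitely many connected components, and $\Psi$ is constant on each of them. As $\chi(\psi)$ is bounded,
$$
\Theta(\eta):=\sup\bigl(\{1\}\cup\theta(\Sigma_\eta)\bigr)
$$
is finite. It is a semialgebraic function of $\eta$, hence $\Theta(\eta)\leq\eta^{-D}$ for some $D$ and all small $\eta$ \cite[2.6.1]{BCR}. Thus $\eta\log\theta\to 0$ uniformly on $\Sigma_\eta$ as $\eta\to 0$.

So, for small $\eta$, a critical point $(w_1,w_2,m)$ with $\chi(s/2)\leq\Psi\leq\chi(t)$ satisfies $s/4\leq\psi(m)\leq t$. The vectors in $\ker du_m$ are tangent to $W_M$ and are killed by $d\theta$. Therefore $m\in Z$.
\medskip

{\it Step \ref{morse.prop}.3. The index.} Take a critical point as above, and set $g':=u(m)$. Choose holomorphic coordinates $z_i$ on $W_i$ centered at $w_i$, and write
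$$
f_1=e^{\alpha_1(z_1)}f_1(w_1)\qtq{and} f_2=f_2(w_2)\,g'^{-1}e^{\alpha_2(z_2)}g',
$$
where $\alpha_i$ is holomorphic with values in $\g$ and $\alpha_i(0)=0$. Then
$$
f=e^vg',\qtq{where} v=\alpha_1+\alpha_2+\tfrac12[\alpha_1,\alpha_2]+\cdots.
$$
Thus $(z_1,z_2)\mapsto(z_1,z_2,m_1,\dots,m_{N-1},e^vm_N)$ is a submanifold of $W_M$. Let $A_i$ be the linear part of $\alpha_i$. On this submanifold, the quadratic Taylor term of $\Psi/\chi'(\psi(m))$ is
$$
\re\bigl(\omega_m(A_1z_1,A_2z_2)+Q_1(z_1)+Q_2(z_2)\bigr)+S_m(A_1z_1+A_2z_2)
+\eta\,\frac{L_1(z_1)+L_2(z_2)}{\chi'(\psi(m))}.
$$
Here $L_i$ is the Levi form of $\log\theta_i$. The complex quadratic form $Q_i$ comes from the quadratic terms of $\xi_m\circ\alpha_i$ and from the $(2,0)$-part of the Hessian of $\log\theta_i$. We have no control over it.

Since $g'$ lies in the compact set $u(Z)$, Lemma~\ref{exh.lem} gives $L_i(z_i)<C'\|A_iz_i\|^2$ for $z_i\neq 0$, where $C'$ depends neither on the point nor on $\eta$. If $\eta C'\leq\delta\chi'(t)$, then the last summand is strictly less than $\delta\bigl(\|A_1z_1\|^2+\|A_2z_2\|^2\bigr)$ for $(z_1,z_2)\neq 0$. Because the inequality is strict and $\dim W_i\leq n$, there are injective linear maps $A'_i$ close to the $A_i$ such that the Taylor term is at most $\mathcal H_\delta(A'_1z_1,A'_2z_2)$. Here $\mathcal H_\delta$ is formed from $\omega_m$, $S_m$ and the $Q_i$, with $T_i$ the image of $A'_i$. By Lemma~\ref{index.lem}, the Hessian of $\Psi$ has index $>r$.
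\medskip

{\it Step \ref{morse.prop}.4.} For small $\eta$ the disc maps into $\bigl(\Psi<\chi(t)\bigr)$ and its boundary into $\bigl(\Psi<\chi(s/2)\bigr)$. Choose regular values $\lambda<\mu$ of $\Psi$ such that $\chi(s/2)<\lambda<\chi(s)$, $\mu<\chi(t)$, and the disc maps into $(\Psi\leq\mu)$. A $C^2$-small perturbation of $\Psi$ in the interior of the compact cobordism $(\lambda\leq\Psi\leq\mu)$ is a Morse function, and its indices are still $>r$. So, up to homotopy, $(\Psi\leq\mu)$ is obtained from $(\Psi\leq\lambda)$ by attaching cells of dimension $>r$. We can therefore push the disc into $(\Psi\leq\lambda)\subset(\psi<s)$. \qed

\begin{say}[Proof of Theorem~\ref{main.thm}]
Set $r:=\rho(G)-c_1-c_2$. Note that $F_g=(\psi=0)\subset I_M$. Discs lift along the fiber bundle $W_M\to I_M$, so Proposition~\ref{morse.prop} also holds for $I_M$.

For general $g$, the map $\pi$ is a topological fiber bundle near $g$ \cite[5.1]{Ver}. Then $(\psi<s)$ deformation retracts to $F_g$ for small $s$. If instead the $Y_i$ are proper, then $\pi$ is proper. In this case, for every $g$ and small $s$, the set $(\psi<s)$ lies in a neighborhood of the compact semialgebraic set $F_g$ that deformation retracts to $F_g$. In both cases we conclude that $F_g\to I_M$ is $r$-connected.

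Let $\Phi^M$ be the homotopy fiber of $I_M\to M$ over $(1,\dots,1)$. Since $M$ is contractible, $F_g\to\Phi^M$ is also $r$-connected. The map $u$ induces a map $\Phi^M\to\Phi_g$ that is the identity on $F_g$. It remains to check that every map of pairs $(D^j,\partial D^j)\to(\Phi_g,F_g)$ factors through $(\Phi^M,F_g)$ for some $N$.

Such a map gives a compact family of paths $\gamma:[0,1]\to G$ starting at $g$. For large $N$, the elements
$$
m_i(x):=\gamma\bigl(\min\{x,\tfrac iN\}\bigr)\cdot\gamma\bigl(\min\{x,\tfrac{i-1}N\}\bigr)^{-1},\qquad 1\leq i\leq N,
$$
all lie in $\Omega$. Then $x\mapsto\bigl(m_1(x),\dots,m_N(x)\bigr)$ is a lift of $\gamma$ to $M$ that starts at $(1,\dots,1)$. It depends continuously on $\gamma$, and it is constant if $\gamma$ is. This is the required factorization. \qed
\end{say}

\begin{rem}
The group need not be reductive. If $G=[G,G]$ and $G'\subset G$ is a Levi subgroup, then $\rho(G)=\rho(G')$, which is the minimum of $h^\vee-1$ over the simple factors of $G'$. Indeed, the conjugates of $\g'$ span $\g$, so every nonzero orbit contains a $\xi$ with $\xi|_{\g'}\neq 0$. The form $\xi([a,b])$ then has rank $\geq 2\rho(G')$ already on $\g'$. The other inequality holds since $G'$ is a quotient of $G$. If $G\neq[G,G]$ then $\rho(G)=0$, and one should apply the theorem to a perfect subgroup that acts transitively, if there is one.
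\end{rem}

\subsection*{Almost homogeneous spaces and other applications}{\ }

The case $r\geq 1$ of Theorem~\ref{main.thm} has an analog in every characteristic. It is proved by counting points, and there $\rho(G)$ appears as the exponent of quasirandomness of $G(\FF_q)$. Second moments were used to prove Bertini theorems in \cite{PS}. For dominant morphisms, results like the next lemma are in \cite{LST, BG}.

\begin{lem}\label{count.lem}
Let $G$ be a simple, simply connected group over an algebraically closed field $k$. Let $W_i$ be irreducible varieties of dimension $n-c_i$ and $f_i:W_i\to G$ quasi-finite morphisms. If $c:=c_1+c_2<h^\vee-1$, then the general fiber of the product map $f:W=W_1\times W_2\to G$ is nonempty and irreducible.
\end{lem}

Proof. The number of geometric irreducible components of the fibers of a morphism is a constructible function. By spreading out and specializing, we may thus assume that everything is defined over a finite field, over which $G$ is split. For a finite extension $\FF_q$ and $x\in\Gamma:=G(\FF_q)$, let $\phi_i(x)$ be the number of $\FF_q$-points of $f_i^{-1}(x)$. These numbers are bounded independently of $q$. Let $D$ be the smallest degree of a nontrivial complex representation of $\Gamma$. By \cite{Gow, BNP},
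$$
\#(W\times_GW)(\FF_q)=\sum(\phi_1*\phi_2)^2\leq
\frac{(\sum\phi_1)^2(\sum\phi_2)^2}{|\Gamma|}+\frac{|\Gamma|}{D}\sum\phi_1^2\sum\phi_2^2.
$$
By \cite{LS, SZ}, $D$ is at least a positive constant times $q^{h^\vee-1}$. The Lang-Weil estimate now shows that the right hand side is
$$
\bigl(1+o(1)\bigr)q^{3n-2c}+O\bigl(q^{3n-c-h^\vee+1}\bigr)=\bigl(1+o(1)\bigr)q^{3n-2c}.
$$
Thus $W\times_GW$ has dimension $\leq 2\dim W-n$, so $f$ is dominant. Moreover, it has only one geometric component of dimension $2\dim W-n$. If the geometric generic fiber of $f$ were reducible, then the pairs of points on the same component, and the pairs on different components, would give at least two. \qed
\medskip

We can now remove the fixed point and the good limit point from the main theorem of \cite{KL}, when the codimensions are small.

\begin{cor}\label{almost.cor}
Let $G$ be a simple, simply connected group over an algebraically closed field $k$. Assume that it acts on a variety $X$ with a dense orbit $X^\circ$ and stabilizer $H$, and let $H_0\subset H$ be the identity component. Let $Y_1,Y_2$ be irreducible, normal varieties and $p_i:Y_i\to X$ quasi-finite morphisms such that the $Y_i^\circ:=p_i^{-1}(X^\circ)$ are nonempty. Assume that $c_1+c_2<h^\vee-1$. Then the following hold for general $g\in G$.
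\begin{enumerate}
\item $F_g^\circ:=Y_1^\circ\times_XgY_2^\circ$ is nonempty and has at most $|H/H_0|$ irreducible components.
\item If $k=\CC$, then the image of $\pi_1(F_g^\circ)\to\pi_1(Y_1)\times\pi_1(Y_2)$ has index $\leq|H/H_0|$, for every base point.
\item For any $k$, the same bound holds for the image in any finite quotient of $\pi_1^{\rm et}(Y_1)\times\pi_1^{\rm et}(Y_2)$ that is fixed in advance.
\end{enumerate}
\end{cor}

Proof. Let $W_i$ be the reduction of $Y_i^\circ\times_{X^\circ}G$. Its irreducible components have dimension $n-c_i$, and $H/H_0$ permutes them transitively. So the diagonal action of $H$ on the components of $W$ has at most $|H/H_0|$ orbits. By Lemma~\ref{count.lem}, each component of $W$ meets $f^{-1}(g)$ in a nonempty, irreducible set. The surjection $f^{-1}(g)\to F_g^\circ$ is $H$-invariant, which gives (1). Applying (1) to connected Galois covers of the $Y_i$ gives (3).

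For (2), let $U_i\subset Y_i^\circ$ be the smooth locus. Then $\pi_1(U_i)\to\pi_1(Y_i)$ is surjective by normality \cite[0.7.B]{FL}, and $U_1\times_XgU_2$ is dense in $F_g^\circ$ by \cite{Kle}. The homotopy fiber product of the $U_i$ over $X^\circ$ fibers over $U_1\times U_2$, and the fiber $\Omega X^\circ$ has $|\pi_1(X^\circ)|=|H/H_0|$ connected components. Thus the fundamental group of each of its components has image of index $\leq|H/H_0|$ in $\pi_1(U_1\times U_2)$. Now use Theorem~\ref{main.thm}. \qed
\medskip

If $X$ is $e$-connected, then so is the map $\Phi_g\to Y_1\times Y_2$. In this range Theorem~\ref{main.thm} compares $F_g$ directly with $Y_1\times Y_2$. In the next examples the $Y_i$ are smooth and connected, and $g$ is general.

\begin{exmp}[Simple groups]
Let $X=G$ be simple and simply connected, hence $2$-connected. If $c_1+c_2\leq h^\vee-3$, then
$$
\pi_1(Y_1\times_GgY_2)\cong\pi_1(Y_1)\times\pi_1(Y_2).
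$$
In particular, if $G\neq\SL_2$ and $D_1,D_2\subset G$ are arbitrary hypersurfaces, then
$$
\pi_1\bigl(G\setminus(D_1\cup gD_2)\bigr)\cong\pi_1(G\setminus D_1)\times\pi_1(G\setminus D_2).
$$
For curves in $\CC^2$, such a product formula is due to Oka and Sakamoto \cite{OS}.
\end{exmp}

\begin{exmp}[Affine quadrics]
Let $X=(x_0^2+\dots+x_l^2=1)$ with $l\geq 3$. It has the homotopy type of $S^l$, and $\rho(\SO_{l+1})=l-2$. So
$$
Y_1\times_XgY_2\to Y_1\times Y_2\qtq{is}(\dim Y_1+\dim Y_2-\dim X-2)\mbox{-connected}.
$$
This is within $2$ of the range for projective space.
\end{exmp}

\begin{exmp}[Bott periodicity]
Let $Y_1=Y_2$ be the open Schubert cell of $X=\LG(l,2l)$. Then $\Phi_g\simeq\Omega X$, and $F_g$ is the space of invertible, symmetric $l\times l$ matrices. We get an $l$-connected map
$$
\mathrm U(l)/\mathrm O(l)\to\Omega\bigl(\Sp(l)/\mathrm U(l)\bigr).
$$
This recovers one of the steps in the proof of the periodicity theorem \cite{Bot}.
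\end{exmp}

\subsection*{Flag varieties and the Coxeter number}{\ }

From now on $G$ is simple. Passing to a finite cover, we may assume that it is simply connected. Sheaves have complex coefficients; see \cite{BBD, HTT} for perverse sheaves and $D$-modules. Call a perverse sheaf on $G$ {\it constant} if it is a direct sum of copies of $\CC_G[n]$. This class is closed under subquotients and extensions. Write $K_1*K_2:=Rm_*(K_1\boxtimes K_2)$, where $m:G\times G\to G$ is the multiplication.

The next proof is modeled on the way Bernstein's inequality gives the global dimension of the Weyl algebra; see \cite[Chapters 2--3]{Bjo}.

\begin{prop}\label{conv.prop}
Let $K_1,K_2$ be perverse sheaves on $G$. Let
\begin{enumerate}
\item either $\sigma=h^\vee-1$,
\item or $\sigma=h-1$, and assume that $K_1$ is equivariant for right translation by a Borel subgroup $B$.
\end{enumerate}
Then $\pH^j(K_1*K_2)$ is constant for $j<\sigma-n$.
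\end{prop}

Proof. Let $M_i$ be the space of global sections of the regular holonomic $D_G$-module that corresponds to $K_i$. Let $U$ be the enveloping algebra of $\g$. Right translations make $M_1$ a right $U$-module, and left translations make $M_2$ a left $U$-module. The fibers of the affine morphism $m$ are the orbits of $(x,y)\mapsto(xg^{-1},gy)$. So the relative de Rham complex of $m$ is a Chevalley-Eilenberg complex, and $\pH^{-i}(K_1*K_2)$ corresponds to the $D_G$-module
$$
\Tor^U_i(M_1,M_2).
$$
Infinitesimal right translations act on it through their action on $M_2$, which commutes with $U$. We show that this action is locally finite if $i>n-\sigma$. It then integrates to an action of $G$ that is compatible with the $\CC[G]$-module structure. So the module is freely generated by its invariants, which are flat sections, and we are done.

Since $\Tor$ commutes with direct limits, it is enough to prove that $\Tor_i^U(L,M_2)$ is finite dimensional for every finitely generated $U$-submodule $L\subset M_1$ and $i>n-\sigma$. Set $E^j:=\Ext^j_U(L,U)$.
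\medskip

{\it Claim \ref{conv.prop}.3.} $E^j$ is finite dimensional for $j>n-\sigma$.
\medskip

Indeed, $E^j$ is finitely generated, of Gelfand-Kirillov dimension $\leq n-j<\sigma$ \cite[Chapter 2]{Bjo}. Let $\mathcal V\subset\g^*$ be the associated variety of its annihilator. It is $G$-invariant, and Gabber's inequality \cite[9.11]{KrL} says that $\dim\mathcal V$ is at most twice the Gelfand-Kirillov dimension of $E^j$. So $\dim\mathcal V<2\sigma$. We need to show that $\mathcal V\subset\{0\}$. In case (1) this holds since $\sigma=\rho(G)$.

In case (2), the action of the Lie algebra of $B$ on $L$ integrates to $B$. Thus $L$ lies in category $\mathcal O$ and has integral weights. The center of $U$ therefore acts on $L$, and hence on $E^j$, through a finite dimensional quotient that is supported at integral characters. So the minimal primes over the annihilator of $E^j$ are primitive ideals with integral infinitesimal character. By \cite{BV}, the associated variety of such an ideal is the closure of a {\it special} nilpotent orbit. The smallest nonzero special orbit has dimension $2h-2$; see \cite[Chapters 6, 8]{CM}. (In types $A,D,E$ it is the minimal orbit. In types $B_l,C_l,F_4,G_2$ it is $[3,1^{2l-2}]$, $[2^2,1^{2l-4}]$, $\tilde A_1$, $G_2(a_1)$, respectively.) This proves the claim.
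\medskip

As $L$ has a finite resolution by finitely generated projective modules, there is a spectral sequence
$$
\Ext^p_U(E^j,M_2)\ \Rightarrow\ \Tor^U_{j-p}(L,M_2).
$$
Only the $E^j$ with $j\geq i$ contribute to $\Tor_i$, and for $i>n-\sigma$ these are finite dimensional. Then $\Ext^p_U(E^j,M_2)=H^p\bigl(\g,(E^j)^*\otimes M_2\bigr)$ is a de Rham cohomology group of a holonomic $D_G$-module, hence finite dimensional. \qed

\begin{say}[Fibers and homotopy fibers]\label{cone.say}
Let $W_i$ be local complete intersections of dimension $n-c_i$, let $f_i:W_i\to G$ be quasi-finite, and let $f:W\to G$ be the product map. Take either $\sigma=h^\vee-1$, or $\sigma=h-1$ if $f_1$ is equivariant for a right $B$-action on $W_1$. Set $r:=\sigma-c_1-c_2$.

The sheaves $\CC_{W_i}[n-c_i]$ are perverse, and direct image by a quasi-finite map is left exact. So $K'_i:=Rf_{i*}\CC[n-c_i]$ lies in $\pD^{\geq 0}$. Since $K'_1*K'_2=Rf_*\CC[2n-c_1-c_2]$, Proposition~\ref{conv.prop} shows that $\pH^j(Rf_*\CC)$ is constant for $j<n+r$.

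Factor $f$ as a homotopy equivalence followed by a fibration $\varphi$, and define $\cN$ by the triangle
$$
R\varphi_*\CC\to Rf_*\CC\to\cN\stackrel{+1}{\longrightarrow}.
$$
The sheaves $R^j\varphi_*\CC$ are constant of finite rank. Hence $\cN$ is bounded below and constructible for a fixed stratification, and $\pH^j(\cN)$ is constant for $j<n+r$. By construction,
$$
H^*(G,\cN)=0.
\eqno{(\ref{cone.say}.1)}
$$
Recall that $\pD^{\geq j}\subset D^{\geq j-n}$. If the lowest nonzero $\pH^j(\cN)$ were constant, then $H^{j-n}(G,\cN)$ would be nonzero. We conclude that
$$
\cN\in\pD^{\geq n+r}\subset D^{\geq r}.
\eqno{(\ref{cone.say}.2)}
$$
Let $\tilde F_g\subset\tilde\Phi_g$ be the fiber and the homotopy fiber of $f$. If $Rf_*\CC$ commutes with restriction to $g$, for instance if $g$ is general, then
$$
\mathcal H^{j}(\cN)_g=H^{j+1}\bigl(\tilde\Phi_g,\tilde F_g;\CC\bigr).
\eqno{(\ref{cone.say}.3)}
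$$
\end{say}

\begin{say}[Proof of Theorem~\ref{cox.thm}]\label{cox.pf}
Apply Paragraph~\ref{cone.say} to (\ref{lift.not}.1), with $B\subset P$ and $\sigma=h-1$. If the $Y_i$ are proper, then $f$ is a fiber bundle followed by a proper map, so (\ref{cone.say}.3) holds for every $g$. We get that $H^j(\tilde\Phi_g,\tilde F_g;\CC)=0$ for $j\leq r$. The pair $(\tilde\Phi_g,\tilde F_g)$ is a principal bundle over $(\Phi_g,F_g)$ with connected group $P$. By the Serre spectral sequence, the two pairs have their first nonzero cohomology in the same degree. This proves (1).

For (2), take $Y_1=Y_2=Y$ and $g=1$. Let $\Lambda$ be the homotopy fiber of $Y\to X$. Then $\Phi_1\to Y$ is a fibration with fiber $\Lambda$, and $F_1\cong Y$ is a section. The fibration is pulled back from the simply connected space $X$, so it has trivial monodromy. Hence the first nonzero groups $H^j(\Phi_1,F_1;\QQ)$ and $\tilde H^j(\Lambda;\QQ)$ occur in the same degree. By (1), $\tilde H^j(\Lambda;\QQ)=0$ for $j\leq h-1-2c$. The Serre spectral sequence of $Y\to X$ now gives (2). \qed
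\end{say}

\subsection*{Examples and optimality}{\ }

\begin{exmp}
The examples of \cite{KL} show that Theorem~\ref{main.thm} is sharp already for $\pi_0$. For instance, take $G=\SL_3$ and $X=\CC^3\setminus\{0\}$, and let the $Y_i$ be the punctured cones over two smooth conics. Here $c_1+c_2=\rho(G)$ and $\Phi_g$ is connected, but $F_g$ consists of $4$ disjoint punctured lines.
\end{exmp}

\begin{exmp}\label{lg.exmp}
Let $Y=\LG(1,2)\times\LG(l-1,2l-2)\subset X=\LG(l,2l)$, where $l\geq 2$. The codimension is $c=l-1$, so $h-2c=2$. Since $b_2(Y)=2$ and $b_2(X)=1$, we have $H^3(X,Y;\QQ)\neq 0$. Thus (\ref{cox.thm}.2) is sharp.
\end{exmp}

For arbitrary $G$ we use the following criterion.

\begin{lem}\label{crit.lem}
In Paragraph~\ref{cone.say}, assume that the $W_i$ are smooth and affine, so that the $K'_i$ are perverse. Let $K_i\subset K'_i$ be perverse subsheaves. Assume that $\pH^{\sigma-n}(K_1*K_2)$ has a simple subobject $A$ which is
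\begin{enumerate}
\item either nonconstant with support $G$,
\item or the intersection complex of a prime divisor.
\end{enumerate}
Then $H^{r+1}(\tilde\Phi_g,\tilde F_g;\CC)\neq 0$ for general $g$.
\end{lem}

Proof. By Proposition~\ref{conv.prop} and the definition of $\cN$, each of the maps
$$
\pH^{\sigma-n}(K_1*K_2)\to\pH^{\sigma-n}(K'_1*K_2)\to\pH^{\sigma-n}(K'_1*K'_2)\to\pH^{n+r}(\cN)=:A'
$$
has constant kernel. Thus $A\subset A'$. If the conclusion fails, then the support of $A'$ has dimension $\leq n-1$ by (\ref{cone.say}.3). So we are in case (2). Now $H^{-n}(G,A'/A)=0$, and together with (\ref{cone.say}.2) this gives injections
$$
\CC=H^{1-n}(G,A)\hookrightarrow H^{1-n}(G,A')\hookrightarrow H^{r+1}(G,\cN).
$$
This contradicts (\ref{cone.say}.1). \qed

\begin{say}[Proof of Theorem~\ref{sharp.thm}]
Set $\nu:=\dim G/B$. We choose the $K_i$ such that $K_1\boxtimes K_2$ is, up to a shift by $\dim B$, the pull-back of a perverse sheaf on $G\times^BG$. Let $K_1\star K_2$ denote the direct image of the latter on $G$. This is the convolution of the Hecke category.

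The complex $K_1*K_2$ is a successive extension of the $(K_1\star K_2)\otimes H^i(B)[\dim B-i]$ for $i\geq 0$. So the lowest nonconstant perverse cohomology sheaves of $K_1*K_2$ and of $(K_1\star K_2)[\dim B]$ are in the same degree, which is $\geq\sigma-n$ by Proposition~\ref{conv.prop}. It follows that the kernel of
$$
\pH^{\sigma-\nu}(K_1\star K_2)\to\pH^{\sigma-n}(K_1*K_2)
$$
is constant. To apply Lemma~\ref{crit.lem}, it is thus enough to find $A$ in $\pH^{\sigma-\nu}(K_1\star K_2)$.
\medskip

For (2), take $\sigma=h-1$ and $B\subset P$. Let $w_0$ be the longest element of the Weyl group, $s$ a simple reflection that does not belong to $P$, and $x:=w_0s$. Then $BxB$ has codimension $1$. The two-sided cell of $x$ is the one whose special representation is the reflection representation twisted by the sign. Hence the value of Lusztig's $a$-function is $a(x)=\nu-(h-1)$; see \cite[Chapters 4--5]{Lu1} and \cite[Chapter 20]{Lu2}.

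Let $d$ be the distinguished involution in the left cell of $x$. By \cite[Chapters 14--15]{Lu2}, the structure constant $h_{x,d,x}$ of the Kazhdan-Lusztig basis has degree exactly $a(x)$. Let $K_1$ and $K_2$ be the intersection complexes of the closures of $BxB$ and $BdB$. By the decomposition theorem, the statement about $h_{x,d,x}$ means that $A:=K_1$ is a direct summand of $\pH^{-a(x)}(K_1\star K_2)$. Note that $-a(x)=\sigma-\nu$.

Every simple reflection of $P$ is a right descent of $x$, hence also of $d=d^{-1}$. So $BxB$ is dense in $W_1:=BxP$, and $BdB$ is dense in $W_2:=PdB$. The $W_i$ are smooth and affine, and $K_i\subset K'_i$. They are the varieties that Notation~\ref{lift.not} attaches to the Schubert cells $Y_1=BxP/P$ and $Y_2=BdP/P$. By Lemma~\ref{crit.lem}, the first nonzero cohomology of $(\tilde\Phi_g,\tilde F_g)$ is in degree $h-c_1-c_2$. As in Paragraph~\ref{cox.pf}, the same then holds for $(\Phi_g,F_g)$. This proves (2). If $G$ is simply laced then $h=h^\vee$, and (1) follows.
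\medskip

For the remaining cases of (1), take $\sigma=h^\vee-1$. The adjoint group of the dual root system has an element of finite order whose centralizer has the following type.
$$
\begin{array}{c|cccc}
G & B_l & C_l & F_4 & G_2\\ \hline
\mbox{centralizer} & C_1\times C_{l-1} & D_l & B_4 & A_2\\
\nu-\nu' & 2l-2 & l & 8 & 3
\end{array}
$$
Here $\nu'$ is the number of positive roots of the centralizer. In each case $\nu-\nu'=\sigma$. Such an element is the same as a rank one local system $\mathcal L$ with finite monodromy on a maximal torus of $B$. The roots of the centralizer are the coroots of $G$ along which $\mathcal L$ is trivial.

We use the monodromic Hecke category of \cite{LY}. Its simple perverse sheaves $\mathrm{IC}(w)_{\mathcal L}$ are the intermediate extensions of the rank one local systems on the cells $BwB$ determined by $\mathcal L$. Let $w'$ be the longest element of the Weyl group of the connected centralizer. Then $K_1:=\mathrm{IC}(w_0)_{\mathcal L}$ and $K_2:=\mathrm{IC}(w')_{\mathcal L}$ are the maximal sheaves of their blocks, and $K_2$ lies in the neutral block. By \cite[Section 6]{LY}, which is valid over any algebraically closed field,
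$$
\pH^{-\nu'}(K_1\star K_2)\cong K_1.
$$
Here $-\nu'=\sigma-\nu$, and $A:=K_1$ is nonconstant with support $G$.

Let $W_1$ and $W_2$ be finite \'etale covers of $Bw_0B$ and $Bw'B$ on which these local systems become trivial. Then $K_i\subset K'_i$, and Lemma~\ref{crit.lem} shows that $\tilde F_g\to\tilde\Phi_g$ is not $(r+1)$-connected. This pair is a fiber bundle over the pair $(\Phi_g,F_g)$ of the Schubert cells $Y_1=Bw_0B/B$ and $Y_2=Bw'^{-1}B/B$. Therefore $F_g\to\Phi_g$ is not $(r+1)$-connected either. \qed
\end{say}

\end{document}
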